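\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\S{\mathbb{S}}
\def\cP{\mathcal{P}}
\def\m{\mathfrak{m}}
\def\ep{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assertion}[theorem]{Assertion}
\numberwithin{equation}{section}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} \emph{#2}\par\smallskip}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1:} \emph{#2}\par\medskip}

\begin{document}

\begin{center}
{\bf \LARGE Analytic capacity and the\\[0.2cm] Nitsche problem for Weingarten surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
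\end{center}

\footnote[0]{\emph{Mathematics Subject Classification}: 53A10, 53C42, 35J60, 30C85.\\ \emph{Keywords}: Weingarten surfaces, Nitsche conjecture, embedded ends, curvature estimates, quasiconformal Gauss map, analytic capacity.}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We solve the Nitsche problem for a class of elliptic Weingarten equations of minimal type that contains all the uniformly elliptic algebraic ones: a properly embedded annular end in a half-space has finite total curvature, and a properly embedded annulus with a compact planar section is rotational. For minimal surfaces, this is Collin's theorem. If the mean curvature of the surface is bounded, the result holds for every elliptic equation of minimal type. The proof rests on two estimates for embedded disks that require no area bound. The first is a one-sided estimate, obtained from the theory of analytic capacity. The second is a curvature estimate for equations that stay away from $H=0$ at large curvatures.
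}
\end{quote}

\section{Introduction}

An oriented surface $\Sigma$ in $\R^3$ is an \emph{elliptic Weingarten surface of minimal type} if its mean curvature $H$ and Gauss curvature $K$ satisfy
\begin{equation}\label{wein}
H=g(H^2-K),\qquad g\in C^2([0,\infty)),\quad g(0)=0,\quad 4t\,g'(t)^2<1 .
\end{equation}
The equation is \emph{uniformly elliptic} if $\sup 4t\,g'(t)^2<1$. We call it \emph{algebraic} if the graph of $g$ lies in an algebraic curve, that is, if \eqref{wein} is a branch of a polynomial relation between $H$ and $K$. Minimal surfaces correspond to $g=0$. We write $\kappa_1\geq\kappa_2$ for the principal curvatures, $\sigma$ for the second fundamental form, and $(x,z)\in\R^2\times\R$ for the points of $\R^3$.

Several parts of the global theory of minimal surfaces have been carried over to \eqref{wein}. Rotational examples and half-space theorems were obtained by Sa Earp and Toubiana \cite{ST} and by Fern\'andez and Mira \cite{FM}. Bernstein-type theorems were proved by Simon \cite{Si} and by Fern\'andez, G\'alvez and Mira \cite{FGM}, through the study of surfaces with quasiconformal Gauss map. Surfaces of finite total curvature, and the asymptotics of their ends, were studied by Espinar and Mesa \cite{EM} and by Barbieri, G\'alvez, Lian and Zhang \cite{BGLZ}.

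These Bernstein and finite total curvature theorems start from a hypothesis on the Gauss map. For minimal surfaces, it is a deep fact that such a hypothesis can be replaced by \emph{embeddedness}. Nitsche \cite{Ni} conjectured that the catenoid is the only minimal surface that cuts each horizontal plane along a Jordan curve. Collin \cite{Co} proved this, together with the generalization to annular ends formulated by Meeks and Rosenberg \cite{MR}. The corresponding questions for \eqref{wein} are the following. By an \emph{annular end} we mean a properly embedded copy of $\S^1\times[0,\infty)$.

\stat{Nitsche problem}{Let $\Sigma$ be a properly embedded annulus that satisfies \eqref{wein} and cuts each horizontal plane along a Jordan curve. Is $\Sigma$ rotational?}

\stat{Generalized Nitsche problem}{Let $A$ be an annular end that satisfies \eqref{wein} and lies in a half-space. Does $A$ have finite total curvature?}

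The half-space condition cannot be omitted, as the surfaces parallel to a helicoid at a small distance show. Collin's proof, and the later one by Colding and Minicozzi \cite{CM1,CM4}, rely on stable minimal surfaces constructed in the complement of $\Sigma$. There is no evident substitute for them here. In general \eqref{wein} is not variational, and two solutions with opposite orientations do not obey a maximum principle.

We answer both problems affirmatively for a large class of equations; see Theorem D and its Corollary below. Our approach is to study only the part of the surface that can be seen from below. This uses no equation, but just the inequalities
\begin{equation}\label{dini}
K\leq0,\qquad |\kappa_1+\kappa_2|\leq h\big(\min\{|\kappa_1|,|\kappa_2|\}\big),\qquad \int_0^\infty\frac{h(s)}{s^2}\,ds\leq\Lambda ,
\end{equation}
where $h:[0,\infty)\to[0,\infty)$ is non-decreasing. A $C^2$ surface that satisfies \eqref{dini} for some $h$ will be called \emph{$\Lambda$-Dini}. Its Gauss map is quasiconformal, with dilatation close to $1$ wherever the curvature is very small or very large. In Section \ref{sec:sheet} we prove (Corollary \ref{onesided}), with $D_r=\{|x|<r\}$:

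\stat{Theorem A}{There is $\ep=\ep(\Lambda)>0$ with the following property. Let $\Sigma\subset\{z>0\}$ be a $\Lambda$-Dini surface, properly embedded in $D_1\times(-1,1)$, whose components are simply connected. If $\Sigma$ meets $D_{1/2}\times(0,\ep]$, then the lowest points of $\Sigma$ over $D_{1/2}$ form a $C^2$ graph over $D_{1/2}$, of slope at most $2$.}

For minimal surfaces, this is contained in the one-sided curvature estimate of Colding and Minicozzi \cite{CM4}, which controls every sheet near the plane and not only the lowest. For embedded disks with quasiconformal Gauss map, the estimate of Schoen and Simon \cite{SS} requires an area bound. Our proof uses neither result. We show that the lower envelope of $\Sigma$ has small total mean curvature. In isothermal parameters, its derivative is then close to a constant plus the Cauchy transform of a small measure. Since continua have large analytic capacity, the envelope cannot be steep along a long curve.

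In Section \ref{sec:ends} we apply this method to ends (Theorem \ref{ends}):

\stat{Theorem B}{There is $\ep=\ep(\Lambda)>0$ such that any $\Lambda$-Dini annular end contained in a region $\{z\geq-\ep|x|-{\rm const}\}$ is a graph outside a compact set, and has finite total curvature.}

The case $\Lambda=0$ is Collin's theorem, in the form given in \cite{CM1}.

The integral in \eqref{dini} diverges if $H$ is comparable to $|\sigma|$ at large curvatures. In Section \ref{sec:est} we show that in this situation embedded disks are more rigid than minimal ones (Theorem \ref{estimate}):

\stat{Theorem C}{Assume that \eqref{wein} is uniformly elliptic and $\liminf_{t\to\infty}|g(t^2)|/t>0$. Then there is $C=C(g)$ such that any compact embedded disk $\Sigma\subset\overline{B_R}$ that solves \eqref{wein}, with $\partial\Sigma=\Sigma\cap\partial B_R$, satisfies $|\sigma|\leq C(1+1/R)$ in the concentric ball $B_{R/2}$.}

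Rescaled helicoids show that this is false for $g=0$. The closest earlier result is the estimate of Meeks and Tinaglia \cite{MT} for disks of non-zero constant mean curvature. Theorem \ref{estimate} also yields a Bernstein theorem with no hypothesis on the Gauss map: a properly embedded, simply connected surface with $\kappa_2=-\mu\kappa_1$ for a positive constant $\mu\neq1$ is a plane.

In Section \ref{sec:nit} we combine Theorems B and C with Alexandrov reflection, used as in Schoen's characterization of the catenoid \cite{Sc} and its Weingarten version \cite{EM}. Theorems \ref{weinends} and \ref{rot} give:

\medskip\noindent{\bf Theorem D:} {\em Let $\Sigma$ satisfy \eqref{wein}, and assume one of the following conditions.
\begin{enumerate}
\item[(i)] $|H|\leq C(1+|\sigma|)^{\alpha}$ on $\Sigma$, for some $C>0$ and $\alpha\in[0,1)$.
\item[(ii)] The equation is uniformly elliptic, and $\liminf_{t\to\infty}|g(t^2)|/t>0$.
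\end{enumerate}
If $\Sigma$ is an annular end contained in a half-space, it has finite total curvature. If $\Sigma$ is connected and properly embedded without boundary, has finite genus and two ends, and meets some plane in a compact set, it is rotational.}\medskip

Condition (i) holds for any $g$ if $\Sigma$ has bounded mean curvature. If \eqref{wein} is algebraic, then $g(t^2)$ either vanishes for large $t$ or is asymptotic to $ct^\alpha$, with $c\neq0$ and $\alpha\leq1$. Therefore:

\stat{Corollary}{The Nitsche problem and the generalized Nitsche problem have an affirmative answer for every uniformly elliptic, algebraic Weingarten equation of minimal type.}

We do not settle these problems for every $g$. What remains open is the case of surfaces of unbounded curvature for which both (ii) and \eqref{dini} fail.

\section{Weingarten surfaces and quasiconformal Gauss maps}\label{sec:pre}

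\subsection{The Dini condition}

Curvatures are taken so that a sphere has $H>0$ for its inner normal. The \emph{slope} of a surface at a point is that of its tangent plane; it equals $|Du|$ for a graph $z=u(x)$.

The class of $\Lambda$-Dini surfaces is invariant under isometries, dilations and changes of orientation. By monotonicity, $h(s)/s\leq\int_s^\infty h(t)t^{-2}dt\leq\Lambda$. Hence a $\Lambda$-Dini surface satisfies
\begin{equation}\label{qc}
\kappa_1+(1+\Lambda)\kappa_2\leq0\qquad\text{for both orientations.}
\end{equation}
By \eqref{qc}, its Gauss map is quasiregular up to orientation. In particular, it is open or constant on each component; see \cite[Section 2]{FGM}.

\begin{lemma}\label{weindini}
A solution of \eqref{wein} that satisfies condition (i) of Theorem D is $\Lambda$-Dini for some $\Lambda$.
\end{lemma}
\begin{proof}
Equation \eqref{wein} can be written as $\kappa_2=f(\kappa_1)$, where $f$ is a decreasing involution of an interval, with $f(0)=0$; see \cite[Section 2]{FGM}. Thus $K\leq0$. If $s=\min|\kappa_i|$ is small, then both principal curvatures are small, and \eqref{wein} gives $|H|\leq Cs^2$. In general $\max|\kappa_i|=s+2|H|$, so (i) gives $|\sigma|\leq C(1+s)$. We can therefore take $h(s)=C\min\{s^2,s^\alpha\}$.
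\end{proof}

\subsection{An index formula}

The next lemma is a variant of Rad\'o's theorem in which the boundary need not be convex. Let $S$ be a compact, connected, orientable immersed surface with slope less than $2$ along $\partial S\neq\emptyset$. Project each boundary curve to $\R^2$, and orient it so that the projection of its collar lies to its left. Let $\tau(S)$ be the sum of the rotation indices of these plane curves.

\begin{lemma}\label{index}
If $S$ satisfies \eqref{qc}, then $\tau(S)\geq\chi(S)$. If equality holds, the slope of $S$ is at most $2$ everywhere. In particular, if $S$ is a disk and $\partial S$ projects injectively, then $S$ is a graph of slope at most $2$ over a Jordan domain.
\end{lemma}
\begin{proof}
For $p\in\R^2$ with $|p|>2$, consider the function $z-p\cdot x$ on $S$. By Sard's theorem applied to the Gauss map, for almost every $p$ its critical points are non-degenerate. They are saddles, since $K\leq0$. Near $\partial S$ we write $S$ locally as $z=u(x)$. The gradient $Du-p$ has winding number zero along each boundary curve, because $|Du|<|p|$. By the Poincar\'e--Hopf formula, the number of critical points is $\tau(S)-\chi(S)$.

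If this number is zero, the Gauss map omits the normals of almost all planes of slope greater than $2$. As it is open or constant, the slope of $S$ is at most $2$. The projection $S\to\R^2$ is then a local diffeomorphism, and the number of preimages of a point is the winding number of the projected boundary about it. For a disk as in the statement we have $\tau(S)=\pm1$, so equality holds and the last claim follows.
\end{proof}

\subsection{Lipschitz envelopes}

Given an immersed $C^2$ surface $Z$ without boundary, we consider the infimal convolution
\begin{equation}\label{env}
w(x)=\inf\{z+|x-y|:(y,z)\in Z\}.
\end{equation}
Assume that, for $x$ in an open set $V$, the infimum is attained in a fixed compact subset of $Z$. Then $w$ is $1$-Lipschitz. Put $W=\sqrt{1+|Dw|^2}$ and $T=Dw/W$. Let $X=(x_1,x_2,w)$, let $\mathbf g=I+Dw\otimes Dw$ be the induced metric, and define the vector fields
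$$Y^k=W\,\mathbf g^{-1}DX^k,\qquad k=1,2,3.$$
Note that $Y^3=T$.

\begin{lemma}\label{envelope}
In these conditions:
\begin{enumerate}
\item[(a)] A minimizer $(y,z)$ for $x\in V$ is a lowest point of $Z$ over $y$, and $Z$ has slope at most $1$ there. A translate of a neighborhood of this point in $Z$ touches the graph of $w$ from above at $x$.
\item[(b)] $w$ is locally semiconcave in $V$. At almost every $x$, its graph has principal curvatures $\lambda_1\geq\lambda_2$, and $\lambda_i\leq\kappa_i$. Here the $\kappa_i$ are those of $Z$ at a minimizer, and both normals point upwards.
\item[(c)] Let $\m=\lambda_1+\lambda_2$. Then $\dv T\leq\m$ in the sense of distributions. Each $\dv Y^k$ is a measure, and for $0\leq\phi\in C_c^\infty(V)$,
\begin{equation}\label{tv}
\int\phi\,d|\dv Y^k|\leq2\int\phi\,\m^++\int|D\phi|\,|Dw| .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
By the triangle inequality, every $(y',z')\in Z$ satisfies $z'\geq z-|y-y'|$. So, near the minimizer, $Z$ is the graph of a function $v$ with $|Dv(y)|\leq1$. Moreover $w(x+\xi)\leq v(y+\xi)+|x-y|$, with equality at $\xi=0$. This is (a). By compactness, these functions $v$ have uniform $C^2$ bounds on disks of a uniform size. So $w$ is locally semiconcave, and (b) follows from Alexandrov's theorem.

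Let $w_j$ be mollifications of $w$, with associated fields $T_j$, $Y_j^k$. Their first and second derivatives converge almost everywhere to those of $w$, and $\dv T_j$ is locally bounded above, uniformly in $j$. Fatou's lemma gives $\dv T\leq\m$. A direct computation shows that $\dv Y_j^k=-\partial_kw_j\dv T_j$ for $k=1,2$. Thus, for every $k$,
$$\int\phi\,|\dv Y_j^k|\leq\int\phi\,|\dv T_j|=2\int\phi\,(\dv T_j)^++\int D\phi\cdot T_j .$$
Now \eqref{tv} follows by dominated convergence.
\end{proof}

\subsection{Cauchy transforms}

For a finite measure $\nu$ in $\C$, let
$$\mathcal C_\rho\nu(\zeta)=\int_{|\zeta-\xi|>\rho}\frac{d\nu(\xi)}{\zeta-\xi}.$$
We denote by $\mathcal C\nu$ the untruncated integral, which converges absolutely almost everywhere. We use the following two theorems, in which $c,C>0$ are absolute constants.
\begin{enumerate}
\item[(T1)] Every continuum $\Gamma\subset\C$ supports a positive measure $\omega$ such that $\omega(\Gamma)\geq c\diam\Gamma$, every disk of radius $r$ has measure at most $r$, and the operators $\psi\mapsto\mathcal C_\rho(\psi\omega)$ have norm at most $1$ on $L^2(\omega)$.
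\item[(T2)] If $\omega$ has the last two properties, then $\omega\{|\mathcal C_\rho\nu|>t\}\leq C\|\nu\|/t$ for every finite complex measure $\nu$ and all $t,\rho>0$.
\end{enumerate}
Statement (T1) combines the classical lower bound $\frac14\diam\Gamma$ for the analytic capacity of $\Gamma$ with Tolsa's characterization of analytic capacity; see \cite{To1} and \cite[Chapters 4 and 6]{To2}. The case of continua goes back to P.~Jones. For (T2), see \cite[Chapter 2]{To2}.

\begin{lemma}\label{cauchy}
Let $\nu$ be a finite $\R^3$-valued measure in $\C$, and let $O$ be a connected open set on which $|\mathcal C\nu|\geq t>0$ almost everywhere. Then $\diam O\leq C\|\nu\|/t$.
\end{lemma}
\begin{proof}
Let $\Gamma\subset O$ be a polygonal arc. By Fubini's theorem, after a small translation of $\Gamma$, the integral $\mathcal C\nu$ converges absolutely and has modulus at least $t$ on $\Gamma$, except for a set of zero length. The measure $\omega$ of (T1) vanishes on sets of zero length. Apply (T2) to the components of $\nu$ at the level $t/2$, and let $\rho\to0$. We get $\omega(\Gamma)\leq C\|\nu\|/t$.
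\end{proof}

\section{The lowest sheet of an embedded surface}\label{sec:sheet}

Let $U\subset\R^2$ be a connected open set. Let $\Sigma\subset\{z>0\}$ be a surface without boundary, possibly disconnected, that is properly embedded in $U\times(-1,1)$. Denote by $u(x)$ the height of the lowest point of $\Sigma$ over $x$, with $u(x)=1$ if there is none. The function $u$ is lower semicontinuous.

\begin{definition}
The \emph{regular set} $G$ of $\Sigma$ consists of the points $x\in U$ such that $u(x)<1$ and the slope of $\Sigma$ at $(x,u(x))$ is less than $2$.
\end{definition}

Since $\Sigma$ is properly embedded, $G$ is open and $u$ is $C^2$ on $G$. The main result of this section makes no assumption on the topology of $\Sigma$.

\begin{theorem}\label{sheet}
Given $\Lambda\geq0$, $\delta>0$ and a compact set $E\subset U$, there is $\ep>0$ with the following property. If $\Sigma$ is as above, is $\Lambda$-Dini, and meets $E\times(0,\ep]$, then every connected subset of $E\setminus G$ has diameter less than $\delta$.
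\end{theorem}

\begin{proof}
Suppose that there are counterexamples $\Sigma_n$ with $\ep_n\to0$. Fix a connected open set $U'$ with $E\subset U'\Subset U$, and a number $d\in(0,1)$ smaller than the distance from $U'$ to $\partial U$. Let $w_n$ be the envelope \eqref{env} of the union of $\Sigma_n$ and the plane $\{z=d\}$. Then $0\leq w_n\leq d$ on $\R^2$, and Lemma \ref{envelope} applies in $U'$. The function $h$ in \eqref{dini} may depend on $n$. We omit the index $n$ when it is fixed.

\step{1}{The functions $w_n$ tend to zero locally uniformly in $U'$.}

After passing to a subsequence, $w_n\to w_\infty\geq0$, and $w_\infty$ vanishes at a point of $E$. Suppose $w_\infty(x_0)>0$, and take any closed disk $\{|x-x_0|\leq\rho\}$ in $U'$. Choose $\rho_0<\rho$ so that $w_\infty>0$ on $\{|x-x_0|\leq\rho_0\}$. On the annulus $\rho_0\leq|x-x_0|\leq\rho$, consider
$$\psi=a\big(|x-x_0|^{-\Lambda-1}-\rho^{-\Lambda-1}\big).$$
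For small $a>0$, the graph of $\psi$ has $\kappa_1+(1+\Lambda)\kappa_2>0$ for the upward normal, and $\psi\leq w_n$ on the boundary of the annulus for large $n$. By Lemma \ref{envelope}(a) and \eqref{qc}, $w_n-\psi$ has no interior minimum. So $w_\infty>0$ on $\{|x-x_0|<\rho\}$. Hence $\{w_\infty>0\}$ is open and closed in $U'$, and must be empty.

\step{2}{The measures $|\dv Y_n^k|$ tend to zero on compact subsets of $U'$.}

We use a measure estimate of Alexandrov--Bakelman--Pucci type, in the sliding form used in \cite{Sa}, at all dyadic radii. Fix an open set $V\Subset U'$ and $0\leq\phi\in C_c^\infty(V)$. Put $\eta=\sup_Vw$, which is positive and tends to zero, and $t_0=\eta^{-1/2}$. By Lemma \ref{envelope}(b) and \eqref{dini}, almost everywhere we have
\begin{equation}\label{super}
\lambda_2\leq0,\qquad \m^+\leq h(-\lambda_2).
\end{equation}

For $t>0$, let $\mathcal K_t$ be the set of $y\in V$ such that some ball of radius $t$ lies under the graph of $w$ and touches it at $(y,w(y))$. These sets increase as $t$ decreases. At the points of $\mathcal K_t$, the function $w$ is touched from both sides by paraboloids of bounded opening. So $w$ is differentiable there, and $Dw$ is locally Lipschitz on $\mathcal K_t$. The center of the ball lies over the point
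$$\Psi_t(y)=y+tT(y).$$
Almost everywhere on $\mathcal K_t$ we have $\lambda_2\geq-1/t$. By \eqref{super}, it follows that
\begin{equation}\label{jac}
\m^+\leq h(1/t)\leq\Lambda/t,\qquad 0\leq\det D\Psi_t=(1+t\lambda_1)(1+t\lambda_2)\leq1+t\m^+ .
\end{equation}

Let $t\leq t_0$ and $x\in{\rm supp}\,\phi$. Raise a ball of radius $t$, centered on the vertical line over $x$, until it touches the graph of $w$. Its top has height at most $\eta$, and the contact point $(y,w(y))$ has non-negative height. Hence $|x-y|^2\leq2t\eta\leq2\eta^{1/2}$. So, for large $n$, the set $\Psi_t(\mathcal K_t)$ contains ${\rm supp}\,\phi$ for all $t\leq t_0$. Define
$$I(t)=\int_{\mathcal K_t}\phi\,\m^+,\qquad J=(1+\Lambda)\,\|D\phi\|_\infty\int_V|Dw| .$$
By the area formula, \eqref{jac}, and $|\phi\circ\Psi_t-\phi|\leq t\|D\phi\|_\infty|Dw|$,
$$\int_V\phi\leq\int_{\mathcal K_t}(\phi\circ\Psi_t)(1+t\m^+)\leq\int_{\mathcal K_t}\phi+t\,\big(I(t)+J\big).$$
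That is,
\begin{equation}\label{abp}
\int_{V\setminus\mathcal K_t}\phi\leq t\,\big(I(t)+J\big).
\end{equation}
Since $\m^+\leq h(2/t)$ on $\mathcal K_{t/2}\setminus\mathcal K_t$, this gives
$$I(t/2)+J\leq\big(1+t\,h(2/t)\big)\big(I(t)+J\big).$$
Now $t\,h(2/t)\leq4\int_{2/t}^{4/t}h(s)s^{-2}ds$. So the sum of these numbers over $t=2^{-j}t_0$, $j\geq0$, is at most $4\Lambda$, and
$$I(t)+J\leq e^{4\Lambda}\big(I(t_0)+J\big)\qquad\text{for all }t\leq t_0 .$$
By \eqref{abp}, the sets $\mathcal K_t$ exhaust almost all of $\{\phi>0\}$ as $t\to0$. By \eqref{jac}, $I(t_0)\leq\Lambda\eta^{1/2}\int\phi$. Together with \eqref{tv}, we obtain
\begin{equation}\label{mass}
\int\phi\,d|\dv Y^k|\leq C(\Lambda,\phi)\Big(\eta^{1/2}+\int_V|Dw|\Big).
\end{equation}
The right-hand side is bounded, because $|Dw|\leq1$. Hence, by Step 1,
$$\int\phi\,\frac{|Dw_n|^2}{W_n}=-\int\phi\,w_n\,d(\dv T_n)-\int w_n\,D\phi\cdot T_n\longrightarrow0 .$$
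As $V$ and $\phi$ are arbitrary, $Dw_n\to0$ in $L^2_{\rm loc}(U')$. A second use of \eqref{mass} completes Step 2.

\step{3}{The envelope is steep near a long path.}

Let $O_n=\{x\in U':w_n(x)<\min\{u_n(x),d\}\}$, which is an open set. For $x\in O_n$, a minimizer in \eqref{env} has $y\neq x$, so $w_n$ decreases at unit rate from $x$ towards $y$. Hence
\begin{equation}\label{eik}
|Dw_n|=1\quad\text{almost everywhere in }O_n .
\end{equation}
If $w_n(x)=u_n(x)<d$, then $x\in G_n$ by Lemma \ref{envelope}(a). So $E\setminus G_n\subset O_n$ for large $n$, and a component of $O_n$ of diameter at least $\delta$ meets $E$.

We translate a point of this intersection to the origin, and dilate by a large fixed factor. We may then assume that the limits of Steps 1 and 2 hold on $D_4$, and that $O_n$ contains a path $\beta_n\subset\overline{D_1}$ from $0$ to $\partial D_1$.

\step{4}{Isothermal parameters.}

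Consider the measurable metric that equals $\mathbf g_n$ on $D_4$ and is Euclidean elsewhere. Its Beltrami coefficient is bounded by a fixed constant less than $1$ and, along a subsequence, tends to zero almost everywhere. Let $\zeta_n:\C\to\C$ be the quasiconformal homeomorphism with this coefficient that fixes $0$ and $1$. Then $\zeta_n$ and $\zeta_n^{-1}$ converge to the identity locally uniformly; see \cite[Chapter 5]{AIM}. For large $n$, the map $F_n=X_n\circ\zeta_n^{-1}$ belongs to $W^{1,2}(D_3,\R^3)$ and is conformal almost everywhere. It converges uniformly to $F_\infty(\zeta)=(\zeta,0)$.

By the conformal invariance of the Dirichlet integral, for $\psi\in C_c^\infty(D_3)$ we have
$$\int DF_n^k\cdot D\psi=\int Y_n^k\cdot D(\psi\circ\zeta_n)=-\int\psi\circ\zeta_n\;d(\dv Y_n^k).$$
So $\nu_n=\Delta F_n$ is a measure on $D_3$, and $\|\nu_n\|\to0$ by Step 2. Write $F_n$ as the logarithmic potential of $\nu_n$ plus a harmonic map. The potential tends to zero in $L^1(D_3)$, so the harmonic part tends to $F_\infty$ in $C^1(D_2)$. Thus, almost everywhere in $D_2$,
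\begin{equation}\label{close}
|DF_n-DF_\infty|\leq\frac1{2\pi}|\mathcal C\nu_n|+o(1),
\end{equation}
where $o(1)$ is uniform.

By \eqref{eik} and conformality, $|DF_n^3|^2=\frac14|DF_n|^2$ almost everywhere in $\zeta_n(O_n)\cap D_2$. The constant matrix $DF_\infty$ is at a positive distance from the closed cone of matrices that satisfy this equality. By \eqref{close}, there is $c_0>0$ such that $|\mathcal C\nu_n|\geq c_0$ almost everywhere in $\zeta_n(O_n)\cap D_2$, for large $n$. This open set contains the path $\zeta_n(\beta_n)$, whose diameter is at least $1/2$. Since $\|\nu_n\|\to0$, this contradicts Lemma \ref{cauchy}.
\end{proof}

We say that a Jordan curve $\gamma\subset\Sigma$ is \emph{visible} if it is the graph of $u$ over a smooth Jordan curve contained in $G$.

\begin{corollary}\label{curve}
Let $E=\{r_1\leq|x|\leq r_2\}\subset U$, with $0<r_1<r_2$, and let $E'\subset U$ be compact. There is $\ep=\ep(\Lambda,U,E,E')>0$ such that, if $\Sigma$ is $\Lambda$-Dini and meets $E'\times(0,\ep]$, then $\Sigma$ contains a visible curve whose projection lies in $E$ and surrounds $\overline{D_{r_1}}$.
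\end{corollary}
\begin{proof}
Apply Theorem \ref{sheet} to $E\cup E'$, with $\delta=r_2-r_1$. No component of the compact set $E\setminus G$ meets both boundary circles of $E$. Hence $(E\setminus G)\cup\partial E$ is the union of two disjoint compact sets, each containing one circle. Take a smooth function equal to $0$ on one of these sets and to $1$ on the other. Some component of an intermediate regular level set separates the two circles, and it lies in $G$.
\end{proof}

\begin{corollary}\label{onesided}
Theorem A holds.
\end{corollary}
\begin{proof}
By Corollary \ref{curve}, there is a visible curve $\gamma$ whose projection surrounds $\overline{D_{1/2}}$. It bounds a disk in $\Sigma$, which by Lemma \ref{index} is a graph of slope at most $2$. No point of $\Sigma$ lies directly below $\gamma$. So the part of $\Sigma$ strictly below this graph is a compact surface without boundary. It is empty, since $K\leq0$.
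\end{proof}

\section{Annular ends with quasiconformal Gauss map}\label{sec:ends}

Theorem B is contained in the following statement.

\begin{theorem}\label{ends}
There is $\ep=\ep(\Lambda)>0$ such that, if $A$ is a $\Lambda$-Dini annular end contained in $\{z\geq-\ep|x|-C\}$ for some $C$, then a subend of $A$ is a graph $z=u(x)$ over the exterior of a Jordan curve. Moreover, $A$ has finite total curvature, and $Du=p+O(|x|^{-\beta})$ for some $p\in\R^2$ and $\beta>0$.
\end{theorem}

\begin{proof}
We first find low points on $A$, by adapting a catenoid barrier argument from \cite{CM1}.

\begin{assertion}\label{low}
For any $\ep>0$, the set $A\cap\{z\leq\ep|x|\}$ is unbounded.
\end{assertion}
\begin{proof}
Otherwise $A\subset\{|x|\leq(z+C')/\ep\}$ for some $C'$. Fix $0<k<1/(1+\Lambda)$, and let $\varrho$ solve
$$\varrho\varrho''=k(1+\varrho'^2),\qquad\varrho(0)=1,\quad\varrho'(0)=2/\ep .$$
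The quotient $(1+\varrho'^2)/\varrho^{2k}$ is constant. So $\varrho$ is defined on $\R$, is positive and convex, and satisfies $\varrho(t)>c|t|$ for some $c>0$.

Choose a point $(x_0,z_0)\in A$ with $x_0\neq0$, so high that $\partial A\subset\{|x|\leq c|z-z_0|\}$. For $\lambda>0$, let
$$V_\lambda=\{|x|<\lambda\,\varrho((z-z_0)/\lambda)\}.$$
Each $V_\lambda$ contains $\partial A$. By convexity, it also contains $\{|x|<\lambda+2(z-z_0)/\ep\}$. Hence $A\setminus V_\lambda$ lies in a compact set independent of $\lambda$, and is empty for large $\lambda$. It contains $(x_0,z_0)$ for small $\lambda$. So, for some $\lambda$, the surface $A$ touches $\partial V_\lambda$ from the inside at an interior point. For the inner normal, the principal curvatures of $\partial V_\lambda$ are $a$ and $-ka$, with $a>0$. This contradicts \eqref{qc}.
\end{proof}

Take a divergent sequence $(x_n,z_n)\in A$ with $z_n\leq\ep|x_n|$. Then $R_n=|x_n|\to\infty$. Dilate $A$ by $1/R_n$ and translate it upwards by $4\ep$. For large $n$, the part of the new surface over $U=\{1/3<|x|<3\}$ has no boundary and lies in $\{z>0\}$. It has a point of height at most $5\ep$ over the unit circle.

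If $\ep=\ep(\Lambda)$ is small, Corollary \ref{curve} gives Jordan curves $\gamma_n\subset A$ with three properties:
\begin{enumerate}
\item $\gamma_n$ projects injectively onto a curve in $\{R_n/2\leq|x|\leq2R_n\}$ that surrounds the origin.
\item The slope of $A$ is less than $2$ along $\gamma_n$.
\item No point of $A$ lies directly below $\gamma_n$.
\end{enumerate}

\begin{assertion}
For large $n$, the curve $\gamma_n$ is not contractible in $A$.
\end{assertion}
\begin{proof}
If $\gamma_n$ bounds a disk, this disk is a graph by Lemma \ref{index}. By (3), the part of $A$ strictly below it is open and closed in $A$. It is also bounded, and hence empty. So the disk consists of lowest points of $A$. If this happened for infinitely many $n$, the union of the disks would be an entire graph in $A\setminus\partial A$. This is impossible, since $A$ is connected.
\end{proof}

After passing to a subsequence, $R_{n+1}>4R_n$, and $\gamma_n\cup\gamma_{n+1}$ bounds an annulus $A_n\subset A$, in such a way that the $A_n$ have disjoint interiors and fill a subend. Let $\tau_n=\pm1$ be the contribution of $\gamma_n$ to $\tau(A_{n-1})$. By Lemma \ref{index},
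$$\tau_{n+1}-\tau_n=\tau(A_n)\geq0 .$$
So $\tau(A_n)=0$ for large $n$, and then $A_n$ has slope at most $2$. Counting preimages by winding numbers, we see that $A_n$ is a graph over the region between the projections of $\gamma_n$ and $\gamma_{n+1}$. Thus a subend of $A$ is a graph with $|Du|\leq2$.

In the coordinate $x$, the stereographic projection of the Gauss map is now, up to conjugation, a bounded quasiregular map on a punctured neighborhood of $\infty$. By Stoilow's factorization \cite{AIM}, it is a quasiconformal homeomorphism of $\C$ followed by a bounded holomorphic function. So it extends H\"older continuously to $\infty$, and near $\infty$ it is constant or has bounded multiplicity. This proves the remaining claims.
\end{proof}

\section{A curvature estimate for embedded Weingarten disks}\label{sec:est}

In this section we need a class of equations that is closed under blow-up. Fix $\Lambda_0\geq1$ and $c_0>0$. For $b\geq0$, let $\cP(b)$ be the class of oriented $C^2$ surfaces such that
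\begin{equation}\label{pinch}
\kappa_2=f(\kappa_1),\qquad H\geq c_0|\sigma|-b,
\end{equation}
for some decreasing $\Lambda_0$-Lipschitz involution $f$ of $\R$ with $f(0)=0$. These surfaces have $K\leq0$ and satisfy \eqref{qc} with $1+\Lambda=\Lambda_0$. Under the hypotheses of Theorem C, all solutions of \eqref{wein} belong, suitably oriented, to one such class. So Theorem C follows from:

\begin{theorem}\label{estimate}
There is $C=C(\Lambda_0,c_0)$ with the following property. If $\Sigma\in\cP(b)$ is a compact embedded disk in $\overline{B_R}$ with $\partial\Sigma=\Sigma\cap\partial B_R$, then $|\sigma|\leq C(b+1/R)$ on $\Sigma\cap B_{R/2}$.
\end{theorem}

\begin{proof}
The plan is to show that a blow-up limit contains a large, nearly flat multivalued graph, and that \eqref{pinch} forbids such a graph. The selection of sectors in Step 5 is modeled on \cite{CM2}, and Step 3 is an intrinsic analogue of \cite{SS}.

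We will use the following regularity fact. On a graph with bounded $C^2$ norm, the equation $\kappa_2=f(\kappa_1)$ is Lipschitz and uniformly elliptic. Nirenberg's estimate \cite[Theorem 12.4]{GT}, applied to difference quotients, gives an interior $C^{2,\alpha}$ bound, with $\alpha\in(0,1)$ independent of $f$. In particular, the induced metric is of class $C^{2,\alpha}$ in isothermal charts.

\step{1}{Limit disks.}

A \emph{limit disk} is a complete, simply connected immersed surface $M\in\cP(0)$ with this property: each compact domain of $M$ is a $C^2$ limit of domains in compact embedded disks $\Sigma_n\in\cP(b_n)$, where $b_n\to0$, and the $\Sigma_n$ are properly embedded in closed balls that exhaust $\R^3$. Each $\Sigma_n$ divides its ball into two regions. We denote by $\Omega_n$ the open one into which its unit normal points.

Since $K\leq0$, the exponential map of a disk is injective on any intrinsic ball that does not reach its boundary. Hence, by the regularity fact, pointed limits with locally bounded curvature are complete and simply connected. In particular, a pointed limit of dilated limit disks with uniformly bounded curvature on larger and larger balls is a limit disk.

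Suppose that the theorem fails. Rescale the counterexamples at a maximum point of $|\sigma|\,{\rm dist}(\cdot,\partial B_R)$, so that $|\sigma|=1$ there. We obtain a non-flat limit disk with $|\sigma|\leq2$. We will prove that there is no such surface. From now on, $\mathcal B_r(p)$ denotes an intrinsic ball.

\step{2}{A volume estimate.}

\begin{assertion}\label{volume}
Put $k=1+2/\alpha$. Let $M$ be a limit disk, $Z\subset\mathcal B_R(p)$ a measurable set, and $0<r\leq R$. If $|\sigma|\leq1/r$ within distance $r$ of $Z$, then $\int_Z(r|\sigma|)^k\leq CR^3/r$.
\end{assertion}
\begin{proof}
We may assume that $r=1$. Fix $s_0>0$, take $q\in Z$ with $s=|\sigma(q)|\geq s_0$, and let $q_n\in\Sigma_n$ be the corresponding points. Near $q_n$, write $\Sigma_n$ as a graph $v$ over its tangent plane, with $\Omega_n$ above it. By the $C^{2,\alpha}$ bound, for $n$ large we have $H\geq c_0s/2$ on a disk $D_\rho$ with $\rho=c_1s^{1/\alpha}$. So, for $0\leq t\leq c_2s$, the graphs of
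$$v+t(\rho^2-|x|^2)$$
over $D_\rho$ have $H\geq c_0s/4>b_n$.

Their interiors lie in $\Omega_n$ for small $t>0$. If one of them reached $\Sigma_n$, the first contact would occur in its interior. There the normal of $\Sigma_n$ would point downwards, and $\Sigma_n$ would have $H<-b_n$, which is impossible. Thus $\Omega_n$ contains the region swept by these graphs. In particular, it contains a ball of radius $c_3s^k$ tangent to $\Sigma_n$ at $q_n$.

Therefore the normal segments of length $c_3s^k/2$ issuing from these points are pairwise disjoint. They lie in a Euclidean ball of radius $R+2$ and, if $c_3$ is small, the normal exponential map has Jacobian at least $1/4$ along them. We compare volumes, and let $n\to\infty$ and then $s_0\to0$.
\end{proof}

\step{3}{Total curvature controls the curvature.}

\begin{assertion}\label{ftc}
A limit disk of finite total curvature is a plane. Moreover, if $M$ is a limit disk and $\int_{\mathcal B_r(p)}|K|\leq\tau$, then $|\sigma(p)|\leq C(\tau)/r$.
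\end{assertion}
\begin{proof}
Let $M$ be a limit disk of finite total curvature. By \eqref{qc}, $\int_M|\sigma|^2<\infty$. White's theorem \cite{Wh} states that a complete surface in $\R^3$ with $\int|\sigma|^2<\infty$ and $K\leq0$ is properly immersed, and that its Gauss map extends continuously to its ends. So the end of $M$ is a $j$-sheeted graph over the exterior of a disk in its limit tangent plane, with slope tending to zero.

Over a large circle, $\Sigma_n$ then contains a closed curve whose height $v_n(\theta)$ has period $2\pi j$. If $j>1$, embeddedness forces $v_n(\theta+2\pi)-v_n(\theta)$ to have a strict sign, contradicting periodicity. So $j=1$, and by Lemma \ref{index} $M$ is an entire graph of bounded slope. Its Gauss map is constant, by Liouville's theorem for quasiregular maps.

If the second claim failed, rescaling at a maximum point of $|\sigma|\,{\rm dist}(\cdot,\partial\mathcal B_r(p))$ would produce a non-flat limit disk of finite total curvature.
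\end{proof}

\step{4}{There are no large multivalued graphs.}

Let $Q_m=\{e^{s+i\theta}:|s|,|\theta|\leq m\}$, viewed in the universal cover of $\C\setminus\{0\}$. We write $dx$ and $D$ for the Euclidean area and derivatives there.

\begin{assertion}\label{multi}
There are $m,\ep_0>0$ such that no non-flat limit disk contains a domain that is a graph $z=u(x)$ over $Q_{m+8}$ with $|Du|\leq\ep_0$.
\end{assertion}
\begin{proof}
Suppose it does. We may assume that the normal of the graph points upwards. Let $u_n\to u$ be the corresponding graphs in $\Sigma_n$, and put $u_n^+(s,\theta)=u_n(s,\theta+2\pi)$ on $Q_{m+1}$. By embeddedness, after a reflection we can assume that $u_n^+>u_n$.

Let $Z_n$ be the part of $\Sigma_n$ strictly between these two sheets, lifted to $Q_{m+1}\times\R$. Both sheets have $\Omega_n$ just above them, so $Z_n$ meets each vertical segment that joins them. Let $w_n$ be the envelope \eqref{env} of $Z_n$, formed with the flat distance of the covering. If $\ep_0=\ep_0(m)$ is small, the two sheets are so close that Lemma \ref{envelope} applies in $Q_m$, and
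$$u_n\leq w_n\leq u_n^+ .$$
A minimizer is a lowest point of $Z_n$, so it has $\Omega_n$ just below it. Hence the mean curvature of $Z_n$ for the upward normal is at most $b_n$ there, and $\dv T(w_n)\leq2b_n$. On the other hand, \eqref{pinch} gives $\dv T(u_n)\geq c_0|D^2u_n|-2b_n$. So the non-negative Lipschitz function $\psi_n=w_n-u_n$ satisfies
$$-\dv(\mathbf a_nD\psi_n)\geq c_0|D^2u_n|-4b_n ,$$
where $\mathbf a_n$ is symmetric, with eigenvalues in $[2^{-3/2},1]$.

In the conformal coordinates $(s,\theta)$, the domain $Q_m$ is a square and the ellipticity bounds are unchanged. The Green function of such an operator is comparable on compact sets to that of the Laplacian \cite{LSW}. By scaling, it is at least an absolute constant $c>0$ on $Q_{m/2}\times Q_{m/2}$. Therefore, on $Q_{m/2}$,
$$u_n^+-u_n\geq\psi_n\geq c\,c_0\int_{Q_{m/2}}|D^2u_n|\,dx-C(m)\,b_n .$$
Let $n\to\infty$, and put $\mu=\int_{Q_{m/2}}|D^2u|\,dx$. We get $u^+-u\geq c\,c_0\,\mu$ on $Q_{m/2}$.

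A constant vector has zero circulation along a circle. Hence
$$(u^+-u)(s,\theta)\leq2\pi\int_\theta^{\theta+2\pi}e^{2s}\,|D^2u|(s,\theta')\,d\theta' .$$
For $m\geq8\pi$, we integrate this over $Q_{m/4}$ with respect to $ds\,d\theta$, and obtain
$$c\,c_0\,\mu\,m^2/4\leq4\pi^2\mu .$$
If $m$ is large, then $\mu=0$. So the Gauss map is constant on an open set, and hence on the whole limit disk. This is a contradiction.
\end{proof}

\step{5}{Construction of a large multivalued graph.}

Let $M$ be a non-flat limit disk with $|\sigma|\leq2$. Use geodesic polar coordinates about a point of $M$, with balls $\mathcal B_R$, and put $\tau(R)=\int_{\mathcal B_R}|K|$. By Assertion \ref{ftc}, $\tau(R)\to\infty$. By Gauss--Bonnet, the length $\ell(R)$ of $\partial\mathcal B_R$ satisfies $\ell'=2\pi+\tau$. Thus
$$\ell(2R)\geq R\,\tau(R),\qquad{\rm Area}(\mathcal B_R)\leq R^2\big(\pi+\tau(R)\big).$$
Assertion \ref{volume} with $r=1/2$ and H\"older's inequality give $\tau(R)\leq CR^{6/k}(R^2\tau(R))^{1-2/k}$ for large $R$. That is, $\tau(R)\leq CR^{k+1}$.

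Fix $\Theta=16(m+10)$ and $L=100\,\Theta\,e^{2m+16}$. By the polynomial bound, there is a sequence of radii $R\to\infty$ for which
$$\tau(LR)\leq L^{k+2}\tau(R).$$
In the rest of the proof, constants may depend on $\Theta$ and $L$.

The circle $\partial\mathcal B_{2R}$ contains at least $\tau(R)/(2\Theta)$ disjoint arcs of length $\Theta R$. The radial geodesics through each arc sweep a sector $S$ of $\mathcal B_{LR}\setminus\mathcal B_{2R}$. At least half of these sectors have total curvature at most $4\Theta L^{k+2}$; we keep only these. Let $S'\subset S$ be the part over the middle half of the arc, between the radii $3R$ and $(L-1)R$.

Radial projection onto $\partial\mathcal B_{2R}$ from the outside does not increase lengths, so $S$ contains the open $R$-neighborhood of $S'$. By Assertion \ref{ftc}, $|\sigma|\leq C/R$ within distance $R/2$ of $S'$. Apply Assertion \ref{volume} to the union of the $R/4$-neighborhoods of the sets $S'$, which are disjoint. For one of these neighborhoods,
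$$R^{-2}\int(R|\sigma|)^k\leq C/\tau(R)\longrightarrow0 .$$
By the $C^{2,\alpha}$ bound, $\sup_{S'}R|\sigma|\to0$ for this sector.

Now dilate by $1/R$. The arc of $S'$ at radius $4$ has length at least $\Theta/2$ and geodesic curvature at least $1/4$. Choose a subarc of total geodesic curvature $\Theta/8$. It has length at most $\Theta/2$, and we parametrize it by its turning angle $\varphi\in[-\Theta/16,\Theta/16]$. Let $P(\varphi,t)$, for $0\leq t\leq L-5$, be the point at distance $t$ along the outgoing radial geodesic. The region so parametrized has bounded intrinsic diameter, and $|\sigma|\to0$ on it. So, after isometries of $\R^3$, its slope tends to zero uniformly, and its horizontal projection $\pi\circ P$ satisfies
$$|\pi(P(\varphi,t))-te^{i\varphi}|\leq\Theta .$$

On the rectangle where $t\geq10\Theta$, this projection lifts to a local diffeomorphism into the universal cover of $\C\setminus\{0\}$. The image of the boundary of the rectangle avoids the sector
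$$\{20\Theta\leq|x|\leq L/2,\ |\theta|\leq m+8\}$$
and winds once around it. Hence a domain of $M$ is a graph over this sector, with slope tending to zero. By the choice of $L$, the sector contains a dilated copy of $Q_{m+8}$. This contradicts Assertion \ref{multi}, and proves the theorem.
\end{proof}

\begin{corollary}
A connected, simply connected, properly embedded surface without boundary in $\cP(0)$ is a plane. This applies, in particular, to the relation $\kappa_2=-\mu\kappa_1$ with $\mu>0$, $\mu\neq1$.
\end{corollary}
\begin{proof}
Since $K\leq0$, the components of its intersection with a generic ball are disks. Apply Theorem \ref{estimate} with $b=0$, and let $R\to\infty$.
\end{proof}

\section{The Nitsche problem}\label{sec:nit}

We start with the first half of Theorem D.

\begin{theorem}\label{weinends}
Let $A$ be an annular end that satisfies \eqref{wein} and one of the conditions (i), (ii), and that lies in a horizontal half-space. Then $A$ has finite total curvature. A subend of $A$ is a graph with
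\begin{equation}\label{exp}
u(x)=a\log|x|+b+\frac{q\cdot x}{|x|^2}+v(x),\qquad|v|+|x|\,|Dv|=O(|x|^{-3/2}),
\end{equation}
for some $a,b\in\R$ and $q\in\R^2$, and $D^2u=O(|x|^{-2})$.
\end{theorem}

\begin{proof}
We first show that, in case (ii), $A$ has bounded curvature. Let $p\in A$ be far from $\partial A$. We claim that every Jordan curve $\gamma\subset A\cap B_2(p)$ is contractible in $A$. Otherwise, $\gamma$ and $\partial A$ bound a compact annulus. Take coordinates $(x,z)$ with $p$ and a fixed point of $\partial A$ on the $z$-axis, symmetric about the origin, and let
$$\Phi=|x|^2-kz^2,\qquad 0<k<1/\Lambda_0 .$$
If $p$ is far enough, $\Phi<0$ on the boundary of the annulus, while $\Phi\geq0$ where it crosses $\{z=0\}$. So $\Phi$ has an interior maximum on it. At that point, choose a symmetric tensor $\mathbf a$ with eigenvalues in $[1,\Lambda_0]$ and $\tr(\mathbf a\sigma)=0$. Then $\tr(\mathbf a\nabla_A^2\Phi)\geq2-2k\Lambda_0>0$, a contradiction.

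The disk bounded by $\gamma$ lies in the convex hull of $\gamma$. So the components of $A$ in generic balls $B_r(p)$, $1<r<2$, are disks. By Theorem \ref{estimate}, $|\sigma|$ is bounded on $A$. Thus (i) holds in both cases.

By Lemma \ref{weindini} and Theorem \ref{ends}, $A$ has finite total curvature and a subend is a graph $u$. Since $u$ is bounded on one side, the limit of $Du$ is zero. Hence $Du=O(|x|^{-\beta})$ for some $\beta\in(0,1]$.

The expansion is obtained by a standard argument; compare \cite{BGLZ}. The function $u_R(x)=u(Rx)/R$ solves \eqref{wein} with $g$ replaced by $g_R(t)=R\,g(t/R^2)$. Near $t=0$, the $g_R$ are bounded in $C^2$ for $R\geq1$. Savin's theorem \cite[Theorem 1.1]{Sa} applies to elliptic equations $F(D^2u,Du)=0$, with $F(0,0)=0$, that are $C^2$ and uniformly elliptic near $(0,0)$. It gives an interior $C^{2,\alpha}$ bound for solutions of sufficiently small oscillation. We apply it to $u_R$ near the unit circle.

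Because planes are solutions, $u_R$ also solves a linear equation $a^{ij}\partial_{ij}u_R=0$, whose coefficients are now bounded in $C^\alpha$. Schauder's estimates give $D^2u=O(|x|^{-1-\beta})$. By \eqref{wein},
$$\Delta u=O\big(|Du|^2|D^2u|+|D^2u|^2\big)=O(|x|^{-1-3\beta}).$$
Subtracting a decaying solution of this Poisson equation, we are left with a harmonic function whose gradient is $O(|x|^{-1})$. So $\beta$ can be replaced by $\min\{2\beta,1\}$. After finitely many steps, $\beta=1$ and $\Delta u=O(|x|^{-4})$. Then \eqref{exp} follows from the expansion of harmonic functions at infinity.
\end{proof}

\begin{theorem}\label{rot}
Let $\Sigma$ be a connected, properly embedded surface without boundary, of finite genus and with two ends, that satisfies \eqref{wein} and one of the conditions (i), (ii). If some plane meets $\Sigma$ in a compact set, then $\Sigma$ is rotational.
\end{theorem}

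\begin{proof}
Take that plane to be horizontal. Each end has a representative in a horizontal half-space. So the ends are graphs $u_1>u_2$ of the form \eqref{exp}, with constants $a_i,b_i$ and $a_1\geq a_2$.

Suppose that $a_2\geq0$. Then the height is bounded below on $\Sigma$. It has no minimum, by the maximum principle. So some end has $a_i=0$ and $0<u_i-b_i=O(|x|^{-1})$. But $u_i$ solves a linear equation $a^{kl}\partial_{kl}u_i=0$ with $a^{kl}\to\delta^{kl}$, for which $|x|^{-1/2}$ is a subsolution near infinity. This gives $u_i-b_i\geq c|x|^{-1/2}$, a contradiction. Thus $a_2<0$, and in the same way $a_1>0$. We can then absorb the third term of \eqref{exp}, and write
$$u_i=a_i\log|x-p_i|+b_i+v_i,\qquad|v_i|+|x|\,|Dv_i|=O(|x|^{-3/2}).$$

Let $\Omega$ be the closed region bounded by $\Sigma$ that lies above $u_1$ and below $u_2$. Fix a horizontal unit vector $e$, and put $\lambda_0=\max_ip_i\cdot e$. For $x\cdot e>\lambda$, let $x^*$ be the reflection of $x$ in the line $\{x\cdot e=\lambda\}$. Let $d>0$. If $\lambda\geq\lambda_0+d$ and $|x^*|$ is large, then
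$$\log\frac{|x-p_i|}{|x^*-p_i|}\geq c(d)\,\frac{\min\{|x-x^*|,|x^*|\}}{|x^*|^2},\qquad|v_i(x)-v_i(x^*)|\leq C\,\frac{\min\{|x-x^*|,|x^*|\}}{|x^*|^{5/2}} .$$
So there is $R(d)$ such that $a_i\big(u_i(x)-u_i(x^*)\big)>0$ whenever $\lambda\geq\lambda_0+d$ and $|x^*|\geq R(d)$. The corresponding strict inequality for $a_i\partial_eu_i$ holds on the line.

Since $a_iu_i\to\infty$, it follows that for large $\lambda$ the reflection of $\Omega\cap\{x\cdot e>\lambda\}$ lies in $\Omega$. Now decrease $\lambda$. By the above, no contact can occur at infinity while $\lambda>\lambda_0$. At an interior or boundary contact point the two surfaces have the same orientation, and the maximum principle gives a plane of symmetry.

If there is no such contact, we reach $\lambda=\lambda_0=p_i\cdot e$ for some $i$. Then $\psi(x)=a_i(u_i(x)-u_i(x^*))$ is non-negative near infinity in the half-plane $\{x\cdot e>\lambda_0\}$. It vanishes on the boundary line and is $O(|x|^{-3/2})$. It solves a linear equation whose principal coefficients tend to $\delta^{kl}$, whose first order coefficients are $o(|x|^{-1})$, and which has no zeroth order term. In polar coordinates about $p_i$, with $0\leq\theta\leq\pi$, the function
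$$\psi_0=r^{-5/4}\big(\sin\theta+\tfrac14\sin^2\theta\big)$$
satisfies $\Delta\psi_0\geq\frac14r^{-13/4}$, so it is a subsolution near infinity. If $\psi\not\equiv0$, the Hopf lemma and the maximum principle give $\psi\geq c\,\psi_0$ near infinity, which is impossible. So $\psi\equiv0$, and by the maximum principle $\Sigma$ is again symmetric.

Thus $\Sigma$ has a vertical plane of symmetry orthogonal to each horizontal direction. Each of these symmetries preserves $u_1$, so its plane contains the vertical line over $p_1$. Hence $\Sigma$ is invariant under the rotations about that line.
\end{proof}

Theorems \ref{weinends} and \ref{rot} prove Theorem D, and with it the Corollary in the introduction.

\end{document}
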